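\documentclass{article}
\usepackage{a4,amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Ho}{{\rm H}^1}
\newcommand{\GL}{{\bf GL}}

\newtheorem{Def}{Definition}[section]
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Rem}[Def]{Remark}
\newenvironment{Proof}{\noindent{\it Proof:}}{\hfill{\it q.e.d.}\par\medskip}

\title{The representation type of the base of a tame Galois covering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\renewcommand\abstractname{R\'esum\'e}
\begin{abstract}
La base d'un rev\^etement galoisien docile est docile d\`es que le groupe n'a
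pas d'\'el\'ement d'ordre \'egal \`a la caract\'eristique du corps. Il en va de
m\^eme pour toute graduation d'une alg\`ebre de dimension finie, et la
condition sur le groupe est alors optimale.
\end{abstract}
\renewcommand\abstractname{Abstract}
\begin{abstract}
The base of a tame Galois covering is tame whenever the group has no element
whose order is the characteristic of the field. This proves the conjecture
that Galois coverings with torsion free group preserve tameness, and extends
it to all groups in characteristic zero. The result holds for arbitrary
gradings of finite dimensional algebras, and for these the condition on the
group is also necessary. A tameness criterion for monomial algebras follows.
\end{abstract}
\bigskip
{\bf 2020 Mathematics Subject Classification:} 16G60 16G20 16W50 16E40

\bigskip
{\bf Keywords}: Galois covering, tame, grading, cohomology, monomial

\section{Introduction}

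A Galois covering $R\to R/G$ replaces the modules over an algebra by graded
modules, which are often much easier to classify. One then needs to know that
the representation type descends from $R$ to $R/G$. For finite type this goes
back to Gabriel \cite{Ga}. Dowbor and Skowro\'nski showed in \cite{DS1} that
$R$ is tame if $R/G$ is tame. The converse for torsion free $G$ is known as
the conjecture that Galois coverings preserve tameness (see \cite{KS}). It
holds if $R$ is locally support-finite \cite{DS1,DLS}, and for certain
coverings whose infinite periodic indecomposable modules are supported on
lines \cite{DS2}. Dowbor proved in \cite{Do1} that, for tame $R$ and torsion
free $G$, the stabilizer of any such periodic module is infinite cyclic. Kasjan
and de la Pe\~na \cite{KP} treated $p'$-residually finite groups, conditionally
on the finite axiomatizability of graded tameness. The torsion free case was
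announced by Drozd and Ovsienko in a preprint on boxes \cite{DO}. The later
survey \cite{KS} records this announcement and still lists the statement as a
conjecture; we make no use of \cite{DO}. As for groups with torsion, finite
groups of invertible order are covered by the theory of skew group algebras
\cite{RR}, whereas Geiss and de la Pe\~na \cite{GP} found a tame double
covering of a wild algebra in characteristic $2$.

Our aim is to prove that {\em $R$ is tame if and only if $R/G$ is tame, for
every group $G$ without an element of order ${\rm char}\,k$} (Theorem
\ref{main}). This contains the conjecture, and in characteristic $0$ it puts no
condition on $G$ at all. It applies to every grading of a finite dimensional
algebra, and in this generality it fails for each of the remaining groups
(Corollary \ref{sharp}).

The proof has some resemblance to Strametz's study \cite{St} of
$\Ho(\Lambda,\Lambda)$ for a monomial algebra $\Lambda$. She computes this
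space from cochains indexed by vertices and arrows, reads it as a tangent
space, and removes a nilpotent part so that only matrix algebras remain. We
use similar cochains with coefficients in $\End_k(M)$, for a module $M$ over $R/G$. If
$V$ is the pull-up of $M$ to $R$, the deformations of $M$ which the covering
does not detect are controlled by $\Ho(G,\End V)$. The main new point is that
the radical of $\End V$ contributes nothing to this group when $R$ is tame.

Section 2 introduces the complex and bounds the fibres of the pull-up functor.
In section 3 we use the five subspace problem twice, to restrict the
indecomposable summands of $V$ and the morphisms between them. The cohomology
is estimated in section 4, which ends with the main Theorem. Section 5
describes the indecomposable $R/G$-modules for torsion free $G$ and
characterizes the tame monomial algebras.

The following conventions are in force everywhere. The field $k$ is
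algebraically closed of characteristic $p\ge0$; the condition that a group has
no $p$-torsion is void if $p=0$. We denote by $R$ a $k$-category such that
$\bigoplus_y(R(x,y)\oplus R(y,x))$ is finite dimensional for every object $x$.
The group $G$ acts on $R$ by $k$-linear automorphisms, freely on the objects,
and $\pi:R\to R/G$ is the projection to the orbit category. Galois coverings of
locally bounded categories are of this form. So is a finite dimensional
$G$-graded algebra $\Lambda$: the objects of $R$ are the elements of $G$, we
have $R(g,h)=\Lambda_{hg^{-1}}$ and $R/G=\Lambda$, and the $R$-modules are the
graded $\Lambda$-modules. A finite set $C$ of objects defines the algebra
$R_C=\bigoplus_{x,y\in C}R(x,y)$. We call $R$ tame if all the $R_C$ are tame,
which is the usual notion for locally bounded categories \cite{DS1}. Finite
type counts as tame.

Except in Theorem \ref{main} we suppose that $G$ has finitely many orbits of
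objects, so that $\Lambda=R/G$ is a finite dimensional algebra. Let $\tilde Q$
be the quiver whose vertices are the objects of $R$ and whose arrows form a
$G$-stable basis of the morphism spaces. Then $Q=\tilde Q/G$ is finite. An
$R$-module $U$ is a $k$-linear functor with finite dimensional values $U_x$;
its total dimension may be infinite. We regard $\supp U=\{x\mid U_x\ne0\}$ as a
full subgraph of $\tilde Q$. By our choice of arrows, the submodule generated
by $U_x$ is supported on $x$ and its neighbours in $\supp U$. A {\em local
morphism} on a set $D$ of vertices is a morphism between restrictions to $D$;
morphisms of $R$-modules are also called global. Translates are defined by
$(gU)_{gx}=U_x$. All $\Lambda$-modules are finite dimensional unless otherwise
stated. The pull-up of $M$ is given by $(\pi^*M)_x=M_{\pi x}$, and the
push-down of $U$ is $\pi_!U=\bigoplus_xU_x$.

\section{Families of modules and the complex of vertices and arrows}

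A family of modules is a morphism from a variety to a variety of module
structures. We shall use four known facts, in which $\Gamma$ is a finite
dimensional algebra.

\begin{itemize}
\item[(T)] If $\Gamma$ is tame, then for each $d$ finitely many families over
open subsets of the affine line contain all indecomposable modules of dimension
$d$ up to isomorphism. This is the definition.

\item[(W)] If $\Gamma$ is not tame, there is an integer $c$ such that for each
$m$ there is a family of pairwise non isomorphic indecomposable modules of
dimension $cm$ over an irreducible variety of dimension $m^2-m+1$. Indeed, by
Drozd's theorem \cite{Dr,CB} some $\Gamma$-$k\langle x,y\rangle$-bimodule, free
of finite rank $c$ on the right, induces a functor which preserves
indecomposability and non isomorphism. Apply it to the modules $k^m$ where $x$
is a fixed diagonal matrix with distinct entries and $y_{1j}=1$ for $j>1$.

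\item[(D)] Every $R$-module is a direct sum of indecomposable modules with
local endomorphism rings (\cite{DS2}, \cite{BC} Theorem 1.1). By Azumaya's
theorem the summands are unique up to isomorphism. The non isomorphisms between
indecomposable modules are stable under sums and under composition with
arbitrary morphisms between indecomposable modules.

\item[(C)] A product of finite dimensional discrete vector spaces is linearly
compact: closed affine subspaces with the finite intersection property have a
common point. Continuous linear images and finite sums of closed subspaces of
such products are closed.
\end{itemize}

\begin{Lem}\label{count}
Let $(N_\tau)_{\tau\in T}$ be a family of modules of dimension $d$ over a tame
algebra. If each isomorphism class has dimension at most $e$ in $T$, then
$\dim T\le d+e$. The same holds for $R$-modules supported on a fixed finite
set, if $R$ is tame.
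\end{Lem}

\begin{Proof}
Taking direct sums in (T), we find finitely many families $(N'_y)_{y\in Y}$
with $\dim Y\le d$ which contain all modules of dimension $d$. The
constructible sets $\{(\tau,y)\mid N_\tau\simeq N'_y\}$ have dimension at most
$d+e$, and their projections cover $T$. For the last assertion restrict to the
finite set.
\end{Proof}

\begin{Rem}\label{field}
Let $X_{d,e}$ be the variety of $\Gamma$-module structures on $k^d$ whose orbit
has dimension $e$. By (W) and the Lemma, $\Gamma$ is tame if and only if
$\dim X_{d,e}\le d+e$ for all $d$ and $e$ (compare \cite{Pe,Ge}). Hence
tameness is unaffected by passing to an algebraically closed extension of $k$.
\end{Rem}

Let $B$ be an indecomposable $R$-module and $f\in\End B$. The generalized
eigenspaces of $f$ decompose $B$, so there is a scalar $\ov f$ which is the
only eigenvalue of $f_x$ for every $x\in\supp B$. We call it the {\em residue}
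of $f$. It defines an algebra morphism $\End B\to k$ with kernel $\rad\End B$,
and it can be read at any one vertex of the support. Taking residues of matrix
entries, we attach to a morphism $\theta:B\otimes F\to B\otimes F'$ a linear
map $\ov\theta:F\to F'$; here $F$ and $F'$ are finite dimensional vector
spaces. The next Lemma is a form of the approximation by fundamental sequences
in \cite{DS2}.

\begin{Lem}\label{extend}
Let $U$ be an $R$-module and $D$ a finite set of vertices. There is a finite
set $D'\supset D$ with the following properties:
\begin{enumerate}
\item[(i)] Every local endomorphism of $U$ on $D'$ agrees on $D$ with a global
one.
\item[(ii)] If $U$ is indecomposable and $U|_D\ne0$, then $U|_D$ is the
restriction of an indecomposable $R_{D'}$-module.
\end{enumerate}
\end{Lem}

\begin{Proof}
{\it (i)}: The images of the spaces $\End(U|_{D'})$ in the finite dimensional
space $\End(U|_D)$ decrease as $D'$ grows. Choose $D'$ with minimal image and
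let $\theta$ belong to this image. For every finite $D''\supset D'$, the
elements of $\prod_x\End_k(U_x)$ which extend $\theta$ and commute with the
arrows inside $D''$ form a non empty closed affine subspace. By (C) these
subspaces have a common point.

{\it (ii)}: By {\it (i)}, an idempotent endomorphism of $U|_{D'}$ has a single
eigenvalue on $U|_D$, so it restricts to $0$ or $1$. Thus in a decomposition of
$U|_{D'}$ exactly one indecomposable summand is non zero on $D$.
\end{Proof}

For a representation $U$ of a quiver we consider the complex
$$\psi_U:\ \mathcal C^0(U)=\prod_x\End_k(U_x)\longrightarrow
\mathcal C^1(U)=\prod_{a:x\to y}\Hom_k(U_x,U_y),$$
where $(\psi_U\eta)_a=U_a\eta_x-\eta_yU_a$. This is the map $\psi_0$ of
\cite{St} with coefficients in $\End_k(U)$. Its kernel is $\End U$. If the
quiver is finite, then $\mathcal C^1(U)$ is the space of representations with
the dimension vector of $U$. The subspace $\im\psi_U$ is tangent to the orbit
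of $U$ and has the same dimension as this orbit, so it is the whole tangent
space.

Let $M$ be a $\Lambda$-module and $V=\pi^*M$. The group $G$ acts on the complex
$\mathcal C^\bullet(V)$ of $\tilde Q$, and the invariants form the complex
$\mathcal C^\bullet(M)$ of $Q$. In particular $(\End V)^G=\End_\Lambda M$. For
a finite set $C$ of vertices let
$r_C:\mathcal C^1(M)\to\mathcal C^1(V|_C)$ be pull-up followed by restriction,
and put
$$Z_C(M)=r_C^{-1}(\im\psi_{V|_C}),\qquad h_C(M)=\dim Z_C(M)/\im\psi_M.$$
In a family, $h_C$ is a constructible function, as it is given by ranks of
matrices.

\begin{Prop}\label{fibre}
\ \begin{enumerate}
\item[(i)] For all large enough finite sets $C$ we have
$h_C(M)\le\dim\Ho(G,\End V)$.
\item[(ii)] Let $(M_\tau)_{\tau\in Y}$ be a family of pairwise non isomorphic
$\Lambda$-modules such that the restrictions $(\pi^*M_\tau)|_C$ are all
isomorphic. If $h_C(M_\tau)\le n$ for all $\tau$, then $\dim Y\le n$.
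\end{enumerate}
\end{Prop}

\begin{Proof}
{\it (i)}: The finite dimensional spaces $Z_C(M)$ decrease with $C$, so they
are eventually constant. By (C) their limit is
$\mathcal C^1(M)\cap\im\psi_V=(\im\psi_V)^G$. The short exact sequence
$0\to\End V\to\mathcal C^0(V)\to\im\psi_V\to0$ yields the exact sequence
$$\mathcal C^0(M)\stackrel{\psi_M}{\longrightarrow}(\im\psi_V)^G
\longrightarrow\Ho(G,\End V).$$

{\it (ii)}: We may suppose that $Y$ is irreducible, that the family lies in one
space of representations of $Q$, and that all its orbits have the same
dimension $e$. The closure $X$ of the union of these orbits is irreducible of
dimension $\dim Y+e$. The linear map $r_C$ sends this union into a single orbit
$\mathcal O$. The set $X\cap r_C^{-1}(\mathcal O)$ is locally closed and dense
in $X$, hence open, and it contains $M_\tau$. Therefore the tangent space of
$X$ at $M_\tau$ lies in $Z_C(M_\tau)$, and $\dim Y+e\le n+e$.
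\end{Proof}

\begin{Rem}
The limit space in {\it (i)}, taken modulo $\im\psi_M$, is the part of
$\Ho(\Lambda,\End_kM)=\Ext^1_\Lambda(M,M)$ which dies in the covering. The
classes coming from $\Ho(G,k)$ rescale the arrows, like the diagonal couples
$(a,a)$ of \cite{St}. We need the whole algebra $\End V$ as coefficients.
\end{Rem}

\section{The indecomposable summands of a pull-up}

In this section $R$ is tame and $G$ is arbitrary. We fix a $\Lambda$-module $M$
of dimension $d$ and put $V=\pi^*M$. Following Dowbor, we call the
indecomposable summands of $V$ its {\em atoms}. Since $gV\simeq V$, the group
$G$ permutes their isomorphism classes. We write
$G_B=\{g\in G\mid gB\simeq B\}$. As $\dim B_x\le d$ for all $x$, we have
$(\rad\End B)^d=0$ for every atom $B$.

\begin{Lem}\label{orbits}
For an atom $B$ the graph $\supp B$ is connected and consists of finitely many
$G_B$-orbits. If the supports of two atoms $B$ and $B'$ have infinite
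intersection, then $G_B\cap G_{B'}$ is infinite.
\end{Lem}

\begin{Proof}
The support is connected because $B$ is indecomposable. We have $gx\in\supp B$
if and only if $(g^{-1}B)_x\ne0$. Only finitely many isomorphism classes of
atoms are non zero at $x$, so these elements $g$ form finitely many cosets
$G_Bg$. This proves the first assertion. An infinite intersection of two
supports therefore contains infinitely many vertices lying in one $G_B$-orbit
and in one $G_{B'}$-orbit. Since $G$ acts freely, they differ by elements of
$G_B\cap G_{B'}$.
\end{Proof}

For torsion free groups the following statement is Dowbor's stabilizer theorem
\cite{Do1}.

\begin{Prop}\label{stab}
The stabilizer $G_B$ of an atom is finite or has an infinite cyclic subgroup of
finite index.
\end{Prop}

\begin{Proof}
Distances are measured in the graph $\supp B$. By Lemmas \ref{extend} and
\ref{orbits} there is an integer $\rho\ge1$ such that every local endomorphism
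of $B$ on a ball of radius $\rho$ agrees with a global one on the concentric
ball of radius $1$. Hence a local morphism $B\otimes F\to B\otimes F'$ on the
$\rho$-neighbourhood of a path has a residue at each vertex of the path, and
this residue is constant along the path.

Fix a vertex $o$ and put $r=\rho+1$. Suppose that some sphere with centre $o$,
say of radius $n$, contains vertices $x_1,\ldots,x_5$ at mutual distances
greater than $2r$. Let $P_i$ be a shortest path from $o$ to $x_i$. If $z\in P_j$
is within distance $r$ of $x_i$, then it is at distance at least $n-r$ from
$o$, hence within distance $r$ of $x_j$. This forces $i=j$. Let $U_i\subset B$
be the submodule generated by the spaces $B_x$ with $x$ in the
$\rho$-neighbourhood of $P_i$. It is finite dimensional, and $(U_j)_{x_i}=0$
for $j\ne i$.

Let $W=k^{2m}$. To subspaces $F_1,\ldots,F_5$ of dimension $m$ with sum $W$ we
attach the module
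$$N_F=\sum_{i=1}^5U_i\otimes F_i\ \subset\ B\otimes W.$$
On a dense open subset of the product of the five Grassmannians, which has
dimension $5m^2$, these modules form a family. Their dimension is at most $cm$,
where $c=\sum_i\dim U_i$.

Let $\theta:N_F\to N_{F'}$ be an isomorphism. Both modules equal $B\otimes W$
on the ball of radius $\rho$ around $o$, so $\theta$ has a residue
$\ov\theta\in\GL(W)$ at $o$. The restriction of $\theta$ to $U_i\otimes F_i$
gives a local morphism $B\otimes F_i\to B\otimes W$ on the $\rho$-neighbourhood
of $P_i$, with residue $\ov\theta|_{F_i}$. At $x_i$ it takes values in
$(N_{F'})_{x_i}=B_{x_i}\otimes F_i'$. Thus $\ov\theta(F_i)=F_i'$ for all $i$.
Each isomorphism class in the family therefore lies in a $\GL(W)$-orbit, and
Lemma \ref{count} gives $5m^2\le cm+4m^2$. This is false for $m>c$.

Consequently every sphere with centre $o$ is covered by four balls of radius
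$2r$. The valencies are bounded, so $\supp B$ has at most linear growth. The
group $G_B$ acts freely on this connected graph with finitely many orbits.
Hence it is finitely generated of at most linear growth, and such a group has a
cyclic subgroup of finite index \cite{WD}.
\end{Proof}

\begin{Rem}\label{vc}
A group $H$ with an infinite cyclic subgroup of finite index has a finite
normal subgroup $N$ such that $H/N$ is infinite cyclic or infinite dihedral
(\cite{SW} Theorem 5.12). Let $t\in H$ lift a generator of the translation
subgroup of $H/N$. The index of $\langle t\rangle$ is $|N|$ or $2|N|$
respectively, and it is the order of a finite subgroup of $H$. If $H$ has no
$p$-torsion, this index is therefore invertible in $k$.
\end{Rem}

Thus an infinite atom has two ends. We show next that a non isomorphism can be
cut into two pieces, one for each end. The role of morphisms between periodic
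atoms in this problem was brought out by Dowbor \cite{Do2}.

\begin{Prop}\label{cut}
Let $B$ and $B'$ be atoms and let $t\in G_B$ have infinite order. Every non
isomorphism $f:B\to B'$ is a sum $f_-+f_+$ of two morphisms such that, for some
finite set $D$, the morphism $f_\pm$ vanishes outside
$\bigcup_{j\ge0}t^{\pm j}D$.
\end{Prop}

\begin{Proof}
If the two supports have finite intersection, take $f_+=f$. Otherwise
$G_B\cap G_{B'}$ has finite index in $G_B$ and in $G_{B'}$, by \ref{orbits} and
\ref{stab}. We may replace $t$ by a positive power, so we assume that it lies
in this intersection. Then $\langle t\rangle$ has finitely many orbits of
vertices and of arrows on $\Sigma=\supp B\cup\supp B'$. Choose
$h:\Sigma\to\Z$ with $h(tx)=h(x)+1$. After replacing $t$ by $t^n$ and $h$ by
$\lfloor h/n\rfloor$ for large $n$, the values of $h$ at neighbouring vertices
differ by at most $1$. We call $h^{-1}(j)$ the level $j$. It is finite and
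meets both supports. We write $[u,v]$ for the union of the levels from $u$ to
$v$.

A local morphism on the levels $\le j$ and one on the levels $\ge j$ can be
glued if they agree on the level $j$. By Lemma \ref{extend} and invariance
under $t$, there is $\rho\ge1$ such that, for all $j$, a local endomorphism of
$B\oplus B'$ on $[j-\rho,j+\rho]$ agrees on the level $j$ with a global one.
Gluing at the levels $u$ and $v$ we obtain, for $u\le v$:
\begin{itemize}
\item[(E)] A local morphism on $[u-\rho,v+\rho]$ between finite sums of copies
of $B$ and $B'$ agrees on $[u,v]$ with a global morphism.
\end{itemize}

Let $K\subset\Hom(B,B')$ be the space of sums $f_-+f_+$, where $f_-$ vanishes
on all high enough levels and $f_+$ on all low enough levels. It is a
sub-bimodule and consists of non isomorphisms. By gluing with zero, it contains
every morphism which vanishes on some level. Suppose that a non isomorphism $f$
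lies outside $K$. The radicals of $\End B$ and $\End B'$ are nilpotent, so
after composing $f$ with suitable elements of them we may also assume that
\begin{equation}\label{socle}
(\rad\End B')f+f(\rad\End B)\subset K.
\end{equation}

Put $s=\rho+2$. Let $U'\subset B'$ be the submodule generated by the levels
$[-\rho,\rho]$. For $1\le i\le5$ let $U_i\subset B$ be generated by the levels
$[-(i+1)s,(7-i)s]$. Take $F_i=k^m$, $F=\bigoplus_iF_i$ and $W=k^{2m}$, and set
$$N_0=\Big(\bigoplus_{i=1}^5U_i\otimes F_i\Big)\oplus(U'\otimes W)\ \subset\
(B\otimes F)\oplus(B'\otimes W).$$
This inclusion is an equality on $[-\rho,\rho]$. A linear map $X:F\to W$ gives
the automorphism
$$\varphi_X=\begin{pmatrix}1&0\\f\otimes X&1\end{pmatrix}$$
of the right hand side. Let $N_X$ be the submodule which equals $N_0$ on the
levels $\le\rho$ and $\varphi_X(N_0)$ on the levels $\ge-\rho$. This is a
family over $\Hom_k(F,W)$, a space of dimension $10m^2$. Its members have
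dimension $cm$, with $c$ independent of $m$.

Let $\theta:N_X\to N_Y$ be an isomorphism. Then $\theta^-=\theta$ is a local
automorphism of $N_0$ on the levels $\le\rho$, and
$\theta^+=\varphi_Y^{-1}\theta\varphi_X$ is one on the levels $\ge-\rho$. Write
$$\theta^\pm=\begin{pmatrix}\alpha^\pm&\beta^\pm\\
\gamma^\pm&\delta^\pm\end{pmatrix}.$$
On the level $0$ the equality $\theta^-\varphi_X=\varphi_Y\theta^+$ gives
\begin{align}
\alpha^-+\beta^-(f\otimes X)&=\alpha^+,\label{eqa}\\
\gamma^-+\delta^-(f\otimes X)&=(f\otimes Y)\alpha^++\gamma^+.\label{eqb}
\end{align}
By (E) each block agrees on the level $0$ with a global morphism, which we
denote by the same letter. We choose some of them as follows.

The component $\alpha^-_{ji}:U_i\otimes F_i\to U_j\otimes F_j$ gives a local
morphism $B\otimes F_i\to B\otimes F_j$ on $[-(i+1)s,\rho]$. We extend it from
$[-(i+1)s+\rho,0]$. For $j<i$ it is zero on the level $-(i+1)s+\rho=-is-2$,
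because $U_j$ is zero there. So its residue vanishes for $j<i$. In the same way
the level $(7-i)s-\rho$ shows that $\alpha^+_{ji}$ has residue zero for $j>i$.
The block $\gamma^-$ gives a local morphism $B\otimes F\to B'\otimes W$ on
$[-2s,\rho]$. We extend it from $[-s,0]$. It is zero on the level $-s$, because
$U'$ is zero there, so its entries lie in $K$. The level $s$ gives the same
conclusion for $\gamma^+$.

Since $f$ is not an isomorphism, (\ref{eqa}) shows that $\alpha^-$ and
$\alpha^+$ have the same residue $\ov\alpha$. Being triangular in both
directions, $\ov\alpha$ preserves each $F_i$. Let $\ov\delta$ be the residue of
$\delta^-$. Denote the corresponding blocks of $(\theta^-)^{-1}$ by primes. On
the level $0$ we have $\alpha'\alpha^-+\beta'\gamma^-=1$ and
$\gamma'\beta^-+\delta'\delta^-=1$. The entries of $\gamma^-$ and $\gamma'$ are
non isomorphisms, so $\ov\alpha$ and $\ov\delta$ are invertible. Finally, the
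difference of the two sides of (\ref{eqb}) vanishes on the level $0$, so its
entries lie in $K$. By (\ref{socle}) the same is true of
$f\otimes(\ov\delta X-Y\ov\alpha)$. As $f\notin K$, we get
$\ov\delta X=Y\ov\alpha$.

Hence $X$ and $Y$ lie in one orbit of $\GL(W)\times\prod_i\GL(F_i)$, a group of
dimension $9m^2$. Lemma \ref{count} gives $10m^2\le cm+9m^2$, which is false
for $m>c$. So $K$ contains all non isomorphisms.
\end{Proof}

\section{The group $\Ho(G,\End V)$ and the tameness of the base}

We keep the notation of section 3. Until Theorem \ref{main} we assume that $R$
is tame and that $G$ has no $p$-torsion. Write $V=\bigoplus_BB\otimes W_B$,
where $B$ runs through the atoms up to isomorphism and $\dim W_B\le d$. Let
$e_B$ be the projection onto $B\otimes W_B$. The sum is finite at every vertex,
so
$$S:=\End V=\prod_{B,B'}\Hom(B,B')\otimes\Hom_k(W_B,W_{B'}).$$
This is a closed subalgebra of $\mathcal C^0(V)$. Let $J\subset S$ be the
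closed subspace of matrices all of whose entries are non isomorphisms.

\begin{Lem}\label{radical}
The space $J$ is the Jacobson radical of $S$. We have $J^d=0$ and
$S/J=\prod_B\End_k(W_B)$, and $G$ permutes the factors as it permutes the
isomorphism classes of atoms.
\end{Lem}

\begin{Proof}
Taking the residues of the diagonal blocks defines a surjection
$S\to\prod_B\End_k(W_B)$ with kernel $J$. It is multiplicative: a residue can
be read at one vertex, where a matrix product has only finitely many non zero
terms, and an endomorphism of $B$ which factors through $B'\not\simeq B$ has
residue zero. Fix a vertex $x$ and let $V'$ be the finite sum of the
$B\otimes W_B$ with $B_x\ne0$. An element of $S$ acts on $V_x$ through its
corner in $\End V'$, and the corners of elements of $J$ lie in $\rad\End V'$.
So the image of $J$ in $\End_k(V_x)$ lies in the radical of a subalgebra, and
its $d$-th power is zero. Thus $J^d=0$, and $J$ is the radical. In particular
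it is $G$-stable, and $g\cdot e_B$ is congruent modulo $J$ to some $e_{B'}$.
These two idempotents are then conjugate, whence $B'\simeq gB$.
\end{Proof}

\begin{Thm}\label{vanish}
We have $\Ho(G,J)=0$.
\end{Thm}

\begin{Proof}
Let $J_n$ be the closure of $J^n$. These are $G$-stable ideals with $J_1=J$,
$J_d=0$ and $JJ_n+J_nJ\subset J_{n+1}$. It suffices to show that
$\Ho(G,J_n/J_{n+1})=0$ for $n\ge1$. As $J_n$ and $J_{n+1}$ are closed, we have
$$J_n/J_{n+1}=\prod_{B,B'}P(B,B'),\qquad
P(B,B')=e_{B'}(J_n/J_{n+1})e_B.$$
The factors depend only on the classes of the idempotents modulo $J$, so $G$
permutes them. By Shapiro's Lemma it remains to prove that $\Ho(L,P)=0$, where
$P=P(B,B')$ and $L=G_B\cap G_{B'}$.

If $L$ is finite, its order is invertible in $k$ and we are done. Otherwise
\ref{stab} and \ref{vc} provide an infinite cyclic subgroup $\langle t\rangle$
of $L$ whose index is invertible in $k$. Restriction embeds $\Ho(L,P)$ in
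$\Ho(\langle t\rangle,P)=P/(1-t)P$. The preimage
$\tilde P=e_{B'}J_ne_B+J_{n+1}$ of $P$ is $t$-stable. Both $\tilde P$ and
$(1-t)\tilde P+J_{n+1}$ are closed by (C).

A dense subspace of $e_{B'}J_ne_B$ is spanned by the products
$u=f_n\cdots f_1$ of non isomorphisms between indecomposable summands of $V$,
starting in a copy of $B$ and ending in a copy of $B'$. Apply Proposition
\ref{cut} to $f_1$. Its two pieces are non isomorphisms, since each vanishes
somewhere on $\supp B$. Hence $u=u_-+u_+$, where $u_\pm\in e_{B'}J_ne_B$
vanishes outside $\bigcup_{j\ge0}t^{\pm j}D$ for a finite set $D$. The sum
$$w=\sum_{j\ge0}t^j\cdot u_+-\sum_{j\ge1}t^{-j}\cdot u_-$$
is finite at each vertex. It defines an element of $\tilde P$ with $(1-t)w=u$.
Therefore $(1-t)\tilde P+J_{n+1}$ is dense in $\tilde P$, hence equal to it,
and $P=(1-t)P$.
\end{Proof}

\begin{Cor}\label{bound}
If $M$ is indecomposable, then the atoms of $V$ form a single $G$-orbit up to
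isomorphism, and $\dim\Ho(G,\End V)\le2d$.
\end{Cor}

\begin{Proof}
By the Theorem, $\End_\Lambda M=S^G\to(S/J)^G$ is surjective and
$\Ho(G,S)\to\Ho(G,S/J)$ is injective. So $(S/J)^G$ is local. Each orbit of
atoms gives an idempotent in it, hence there is only one orbit. Fix an atom $B$
and put $H=G_B$ and $E=\End_k(W_B)$. By Shapiro's Lemma $E^H$ is local and
$\Ho(G,S/J)=\Ho(H,E)$. This is zero if $H$ is finite.

Otherwise take $N$ and $t$ as in Remark \ref{vc}. All automorphisms of $E$ are
inner, so $E^N$ is the commutant of a twisted group algebra of $N$. By
Maschke's Theorem $E^N=\prod_i{\rm M}_{m_i}(k)$ with $\sum_im_i\le d$. We have
$$\Ho(H,E)=\Ho(H/N,E^N)\subset\Ho(\langle t\rangle,E^N),$$
and the last space has the same dimension as the fixed algebra $A=(E^N)^t$.
This algebra is a product, over the $t$-orbits of simple factors, of
centralizers of matrices $T_i\in\GL(m_i,k)$. The total number $b$ of Jordan
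blocks of the $T_i$ is the size of a complete set of primitive orthogonal
idempotents of $A$. A matrix commuting with $T_i$ is determined by its values
on one generator of each block, so $\dim A\le bd$.

If $H/N$ is cyclic, then $A=E^H$ is local and $b=1$. If $H/N$ is dihedral, then
$p\ne2$ and $E^H$ is the fixed algebra of an automorphism $\sigma$ of $A$ with
$\sigma^2=1$. Taking invariants is exact, so $(A/\rad A)^\sigma$ is local too.
Hence $\sigma$ is transitive on the simple factors of $A/\rad A$. If it
exchanges two factors, each is isomorphic to the fixed algebra and so equals
$k$. If there is one factor, $\sigma$ is conjugation by a diagonalizable matrix
with local centralizer, and this factor equals $k$. In all cases $b\le2$.
\end{Proof}

\begin{Thm}\label{main}
Let $G$ be a group without $p$-torsion acting on $R$, freely on the objects.
Then $R$ is tame if and only if $R/G$ is tame.
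\end{Thm}

\begin{Proof}
Both conditions concern finitely many orbits at a time, so we may assume that
$\Lambda=R/G$ is a finite dimensional algebra.

Suppose that $R$ is tame. Choose representatives of the orbits of objects. The
elements $g$ with $R(x,gy)\ne0$ for two representatives $x,y$ generate a
finitely generated subgroup. Replacing $G$ by it, and $R$ by the full
subcategory on its orbits through the representatives, does not change
$\Lambda$. So we may assume that $G$ is countable. By Remark \ref{field} we may
assume that $k$ is uncountable. Let $(M_\tau)_{\tau\in T}$ be a family of
pairwise non isomorphic indecomposable $\Lambda$-modules of dimension $d$, with
$T$ irreducible. By (W) it is enough to prove that $\dim T\le2d+1$.

Fix families as in (T) for all the algebras $R_{D'}$ and all dimensions. A
{\em datum} $\Delta$ consists of a finite set $C$, elements
$g_1,\ldots,g_n\in G$, a finite set $D'$ containing all $g_i^{-1}C$, and one of
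the chosen families $(U_\lambda)$ of $R_{D'}$-modules. There are countably many
data. Let $T_\Delta$ be the constructible set of those $\tau$ for which
$$h_C(M_\tau)\le2d\qquad\mbox{and}\qquad
(\pi^*M_\tau)|_C\simeq\bigoplus_{i=1}^n(g_iU_\lambda)|_C\quad
\mbox{for some }\lambda.$$
For each value of $\lambda$ these conditions define a constructible set of
dimension at most $2d$, by Proposition \ref{fibre} {\it (ii)}. Hence
$\dim T_\Delta\le2d+1$.

Every $\tau$ lies in some $T_\Delta$. Indeed, by \ref{fibre} {\it (i)} and
\ref{bound} there is a finite set $C$, meeting the support of $\pi^*M_\tau$,
with $h_C(M_\tau)\le2d$. By \ref{bound} again, the summands of $\pi^*M_\tau$
which are non zero on $C$ are translates $g_1B,\ldots,g_nB$ of one atom, listed
with multiplicity. By Lemma \ref{extend} {\it (ii)} the restriction of $B$ to
$\bigcup_ig_i^{-1}C$ is also the restriction of an indecomposable module over
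some $R_{D'}$, that is, of some $U_\lambda$. An irreducible variety over an
uncountable field is not a countable union of constructible subsets of smaller
dimension. Thus $\dim T\le2d+1$, and $\Lambda$ is tame.

The converse is the result of \cite{DS1}; we include the argument, since $R$
need not be basic. Suppose that some $R_C$ is not tame, and apply the fully
faithful functor $R\otimes_{R_C}-$ to the families of (W). On dense open
subsets we get families of pairwise non isomorphic indecomposable $R$-modules
$U_\tau$. They have $m^2-m+1$ parameters, dimension at most $c'm$, and support
in a finite set $C'$, with $c'$ and $C'$ independent of $m$. We have
$\pi^*\pi_!U_\tau=\bigoplus_ggU_\tau$. So $\pi_!U_\sigma\simeq\pi_!U_\tau$
implies $U_\sigma\simeq gU_\tau$ for one of the finitely many $g$ with
$gC'\cap C'\ne\emptyset$. The family $(\pi_!U_\tau)$ thus has finite
isomorphism classes, and for large $m$ Lemma \ref{count} shows that $\Lambda$
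is not tame.
\end{Proof}

A graded algebra is called graded tame if the category $R$ attached to it in
the Introduction is tame.

\begin{Cor}\label{sharp}
For a group $G$ the two statements below are equivalent:
\begin{enumerate}
\item[(i)] $G$ has no $p$-torsion.
\item[(ii)] Every graded tame finite dimensional $G$-graded $k$-algebra is
tame.
\end{enumerate}
\end{Cor}

\begin{Proof}
{\it (i)} $\Rightarrow$ {\it (ii)}: This is a case of the Theorem.

{\it (ii)} $\Rightarrow$ {\it (i)}: Suppose that $G$ has a subgroup $H$ of
order $p$. Let $\Gamma$ be the tame algebra $k[y,z]/(y,z)^2$, and grade
$\Lambda=\Gamma\otimes kH$ by $\Lambda_h=\Gamma\otimes h$. Every $R_C$ is
Morita equivalent to a product of copies of $\Gamma$, so $\Lambda$ is graded
tame. But $kH\simeq k[x]/(x^p)$, so $\Lambda$ has the wild quotient
$k[x,y,z]/(x,y,z)^2$.
\end{Proof}

\section{Application to torsion free groups and to monomial algebras}

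Let $R$ be tame and $G$ torsion free. By \ref{stab} and \ref{vc} the stabilizer
$H$ of an atom $B$ is trivial or infinite cyclic. In the first case $B$ is
finite dimensional. In the second case we choose a generator $t$ and an
isomorphism $tB\simeq B$, which makes $B$ an $H$-equivariant module. Then
$\pi_!B$ is a $\Lambda$-$k[t,t^{-1}]$-bimodule, free of finite rank on the
right by Lemma \ref{orbits}. The following description was obtained in
\cite{DS2} under additional hypotheses on the covering; see also \cite{DO}.

\begin{Thm}
Let $R$ be tame and $G$ torsion free, and let $M$ be an indecomposable
$\Lambda$-module. Then either $M\simeq\pi_!B$ for a finite dimensional
indecomposable $R$-module $B$, or
$$M\simeq\pi_!B\otimes_{k[t,t^{-1}]}k[t]/(t-\lambda)^m$$
for an atom $B$ with infinite cyclic stabilizer, $\lambda\in k^*$ and $m\ge1$.
\end{Thm}

\begin{Proof}
Let $B$ be an atom of $V=\pi^*M$, with stabilizer $H$. Its multiplicity space
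$W$ is canonically the quotient of $\Hom(B,V)$ by the morphisms which are not
split monomorphisms. The equivariant structures of $B$ and $V$ make $W$ a
$kH$-module. Put $M'=\pi_!B\otimes_{kH}W$. Its pull-up is the induced
equivariant module $V'=\bigoplus_{gH}g(B\otimes W)$, so the multiplicity space
of $B$ in $V'$ is again the $kH$-module $W$. By Corollary \ref{bound} all atoms
of $V\oplus V'$ are translates of $B$.

Now let $S$ and $J$ refer to $M\oplus M'$. Then
$(S/J)^G=\End_{kH}(W\oplus W)$, and by Theorem \ref{vanish} each element of
this algebra lifts to $\End_\Lambda(M\oplus M')$. Lift the two identity maps
between the copies of $W$ and take the off-diagonal components. We get
morphisms $M\to M'$ and $M'\to M$ whose two composites are identities modulo
$J$. Since $J$ is nilpotent, $M\simeq M'$. As $M$ is indecomposable, so is the
$kH$-module $W$. Thus $W=k$ if $H$ is trivial, and
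$W\simeq k[t]/(t-\lambda)^m$ otherwise.
\end{Proof}

Finally let $\Lambda=k\Delta/\langle Z\rangle$ be a finite dimensional monomial
algebra, where $\Delta$ is a connected quiver and $Z$ is a minimal set of paths
of length at least $2$. Let $\tilde\Delta$ be the tree which is the universal
cover of $\Delta$, and let $\tilde Z$ be the set of all lifts of the paths in
$Z$. For a finitely supported function $z$ on the vertices of $\tilde\Delta$
put
$$q(z)=\sum_xz_x^2-\sum_{(x\to y)\in\tilde\Delta_1}z_xz_y
+\sum_{(x\leadsto y)\in\tilde Z}z_xz_y.$$

\begin{Cor}
The monomial algebra $\Lambda$ is tame if and only if $q(z)\ge0$ for all
finitely supported $z$ with non negative integer values.
\end{Cor}

\begin{Proof}
The category $R=k\tilde\Delta/\langle\tilde Z\rangle$ is a Galois covering of
$\Lambda$ with free group. By Theorem \ref{main}, $\Lambda$ is tame if and only
if $R$ is. Every finite set of vertices lies in a finite subtree, and tameness
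passes to full subcategories. So $R$ is tame if and only if $R_C$ is tame for
every finite subtree $C$. Such an algebra $R_C$ is strongly simply connected,
and its Tits form is the restriction of $q$. A strongly simply connected
algebra is tame if and only if its Tits form is non negative on non negative
vectors (\cite{BPS} Main Theorem; for trees see \cite{Br}).
\end{Proof}

\end{document}
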